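\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Bir}{{\rm Bir}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}

\begin{document}
\title{Finiteness of {\bf B}-representations via residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
{\bf B}-representations of log canonical pairs are shown to be finite by a short induction on residues, which needs no semi-ampleness, no minimal model program and no variation of Hodge structure. We then recover the reduction of relative abundance for slc pairs to the log canonical case.
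\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\C$. To produce pluricanonical sections on a semi-log canonical pair, one looks for sections on the normalization whose residues match along the double locus. Fujino \cite{Fujino00} observed that they can be obtained by symmetrizing, provided that crepant birational maps act on sections through a finite group. We first fix the terminology.

\begin{definition}
Let $X$ be a normal projective variety and $\Delta$ a $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. A birational map between two such pairs is {\it {\bf B}-birational} if their log canonical divisors have the same pull back to a common resolution. The {\bf B}-birational self-maps form a group $\Bir(X,\Delta)$. For $m\ge1$, we regard $H^0(X,m(K_X+\Delta))$ as the space of rational $m$-canonical forms $\eta$ with ${\rm div}(\eta)+m\Delta\ge0$. The action $\rho_m$ of $\Bir(X,\Delta)$ on this space by pull back is the {\it {\bf B}-representation}.
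\end{definition}

Our main purpose is a short proof of the following statement.

\begin{theorem}\label{t-main}
If $(X,\Delta)$ is a projective log canonical pair, then $\rho_m(\Bir(X,\Delta))$ is finite for every $m\ge 1$.
\end{theorem}

Here is the idea. Up to birational equivalence, there are only finitely many ways to take the residue of a logarithmic form along a divisor over $X$. By induction on the dimension, a subgroup of finite index therefore fixes the residues along the boundary. For $g$ in this subgroup, $g^*\eta-\eta$ has no residues, so it has finite volume, and the classical argument for forms of finite volume applies to it.

The proof occupies Sections 2 and 3. Apart from basic facts, it quotes only resolution of singularities, Zariski's lemma on divisorial valuations and the Jordan--Schur theorem.

\begin{rmk}
Hacon and Xu \cite[1.2]{HX16} proved \eqref{t-main} for dlt pairs with $K_X+\Delta$ semi-ample and $m$ sufficiently divisible. They use the canonical bundle formula, variations of mixed Hodge structure, and the case of Kodaira dimension $0$ from \cite{Gongyo13}; see also \cite[Section 10.5]{Kollar13}. Fujino and Gongyo \cite[1.1]{FG14} proved the semi-ample case by treating in turn sub klt, big and semi-ample pairs. They use dlt modifications and a uniform bound on the Betti numbers of a family of cyclic covers. Fujino and J. Xu \cite{FX25} deduced the case of pairs with a good minimal model, for divisible $m$. The existence of good minimal models has since been announced (see \cite{OpenAI26} and the introduction of \cite{HLS26}). None of these results is used here.

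Several ingredients are borrowed. Lemma \ref{l-int}(1) is the argument of Nakamura--Ueno and Deligne \cite[\S14]{Ueno75}, in the integrable setting of \cite{Gongyo13,FG14}. Allowing all birational maps that preserve a space of forms is an idea of \cite[\S3.1]{FG14}. Restricting {\bf B}-birational maps to lc centers goes back to \cite{Fujino00} (cf. \cite[2.16]{FG14}). Lemma \ref{l-toric} is the familiar toric description of lc places, and related residue computations appear in \cite{CKT23,HLS26}. The simplification comes from running the induction on arbitrary spaces of logarithmic forms, and from integrating only the differences $g^*\eta-\eta$.
\end{rmk}

For completeness, Section 4 derives the application to abundance obtained in \cite[1.4]{HX16}.

\begin{theorem}\label{t-slc}
Suppose that $(X,\Delta)$ is semi-log canonical and projective over a scheme $S$ of finite type over $\C$. If the pull back of $K_X+\Delta$ to the normalization of $X$ is semi-ample over $S$, then so is $K_X+\Delta$.
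\end{theorem}

\begin{rmk}
The proof in \cite{HX16} relies on Koll\'ar's theory of quotients by finite equivalence relations. We use a birationally invariant form of Fujino's admissible sections instead. That method is due to \cite{Fujino00}; see \cite{FG14} for all dimensions and \cite{Fujino25} for the relative setting. The minimal model program enters only in Section 4.
\end{rmk}

\section{Residue construction}

For a variety $X$ of dimension $n$, let $\Omega_m(X)=(\bigwedge^n\Omega_{\C(X)/\C})^{\otimes m}$ be the space of rational $m$-canonical forms. For a tuple of functions $x=(x_1,\dots,x_k)$, write $dx=dx_1\wedge\dots\wedge dx_k$ and $d\log x=dx/(x_1\cdots x_k)$.

\begin{construction}\label{c-res}
Let $E$ be a prime divisor over $X$. In its valuation ring, choose a uniformizer $x$ and a tuple $z$ which restricts to a transcendence basis of $\C(E)$. A form $\eta\in\Omega_m(X)$ with a pole of order at most $m$ along $E$ can be written as $u\,(d\log x\wedge dz)^m$ with $u$ regular along $E$. Its {\it Poincar\'e residue} is
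$$r_E(\eta)=u|_E\,(dz)^m\in\Omega_m(E).$$
It is independent of the choices, and it vanishes exactly when the pole has order less than $m$. A map $g\in\Bir(X)$ carries $E$ to a divisor $g(E)$ over $X$ and induces a birational map $h:E\dashrightarrow g(E)$. By transport of structure,
$$r_E\circ g^*=h^*\circ r_{g(E)}.$$

Now let $X$ be smooth and $D$ a reduced simple normal crossing (snc) divisor. A form $\eta\in H^0(X,m(K_X+D))$ has a pole of order at most $-m\,a(E,X,D)\le m$ along $E$, where $a$ denotes the discrepancy. Thus $r_E(\eta)$ is always defined. It is zero unless $E$ is an {\it lc place}, that is, unless $a(E,X,D)=-1$. If $E$ is a component of $D$, then by adjunction
$$r_E(\eta)\in H^0\big(E,m(K_E+(D-E)|_E)\big).$$
\end{construction}

The center $Z$ of an lc place is a {\it stratum}, i.e., an irreducible component of an intersection of components of $D$. Otherwise, near the generic point of $Z$, we could add to $D$ a divisor through $Z$ and keep it snc, which would give a discrepancy less than $-1$.

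At the generic point of each stratum $Z$, fix equations $x=(x_1,\dots,x_k)$ of the components of $D$ through $Z$, and a tuple $z$ restricting to a transcendence basis of $\C(Z)$. Then $(d\log x\wedge dz)^m$ generates $\cO_X(m(K_X+D))$ there. The next lemma says that, birationally, the residue map of an lc place depends only on its center.

\begin{lemma}\label{l-toric}
Let $E$ be an lc place of $(X,D)$ with center $Z$. There is a birational map $\phi:E\dashrightarrow Z\times(\P^1)^{k-1}$ over $Z$ such that
$$r_E\big(u\,(d\log x\wedge dz)^m\big)=\phi^*\big(u|_Z\,(d\log t\wedge dz)^m\big)$$
for all $u\in\cO_{X,Z}$, where $t$ denotes the coordinates of $(\P^1)^{k-1}$.
\end{lemma}

\begin{proof}
Blow up the center of $E$ repeatedly. By Zariski's lemma \cite[2.45]{KM98}, the center becomes a divisor after finitely many steps. The blow up of a stratum, with the reduced preimage of the boundary, is again an snc pair and is crepant. So all the successive centers are strata.

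We claim that for each of these centers $Z'$, of codimension $l$, there are functions $y=(y_1,\dots,y_k)$ with $d\log y=\pm\, d\log x$ such that, at the generic point of $Z'$,
\begin{itemize}
\item $y_1,\dots,y_l$ define the boundary components through $Z'$, and
\item $y_{l+1},\dots,y_k$ are units whose restrictions generate $\C(Z')$ over $\C(Z)$.
\end{itemize}
At the start take $y=x$. After blowing up $Z'$ and renumbering, the generic point of the new center lies in the chart with coordinates $y_1,y_2/y_1,\dots,y_l/y_1$. Being a stratum which dominates $Z'$, this center is cut out by $y_1$ and some of the ratios, and the other ratios generate its function field over $\C(Z')$. Replacing $y_2,\dots,y_l$ by the ratios does not change $d\log y$. The claim follows after reordering.

At the end $l=1$, and $t=(y_2,\dots,y_k)|_E$ defines $\phi$. If $d\log y=-d\log x$, then $k>1$ and we replace $y_k$ by $1/y_k$. The formula is now the definition of $r_E$.
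\end{proof}

\section{Finiteness of {\bf B}-representations}

The following form of \eqref{t-main} is suited to induction.

\begin{theorem}\label{t-forms}
Let $X$ be a smooth projective variety, $D$ a reduced snc divisor and $V\subset H^0(X,m(K_X+D))$ a linear subspace. Then the group
$$G=\{g^*|_V\ :\ g\in\Bir(X),\ g^*V=V\}\subset\GL(V)$$
is finite.
\end{theorem}

\begin{proof}[Proof of \eqref{t-main}]
Take a log resolution $p:W\to X$ and write $K_W+B=p^*(K_X+\Delta)$. Then $B\le D:={\rm Supp}\,B$. Hence $V=H^0(X,m(K_X+\Delta))$ is a subspace of $H^0(W,m(K_W+D))$. It is preserved by $\Bir(X,\Delta)\subset\Bir(W)$, so \eqref{t-forms} applies.
\end{proof}

A form $\omega\in\Omega_m(X)$, locally equal to $u\,(dz)^m$, defines a measure $|\omega|^{2/m}=|u|^{2/m}|dz|^2$ on $X$. Proper subvarieties have measure zero, so this construction commutes with birational maps. We call $\omega$ {\it integrable} if the total mass is finite. A form with poles only along $D$, all of order less than $m$, is integrable, because $\prod|x_i|^{-2(m-1)/m}$ is locally integrable.

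\begin{lemma}\label{l-int}
Let $X$ be smooth and projective of dimension $n\geq1$, and let $\omega\in\Omega_m(X)$ be nonzero and integrable.
\begin{enumerate}
\item Only finitely many $\lambda\in\C^*$ satisfy $g^*\omega=\lambda\omega$ for some $g\in\Bir(X)$.
\item There are no $g\in\Bir(X)$ and $\eta\in\Omega_m(X)$ with $g^*\omega=\omega$ and $g^*\eta=\eta+\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose first that $m=1$. Being square integrable, $\omega$ has no poles. It is closed, and it is not exact since $\int_X\omega\wedge\bar\omega\ne0$. So its periods on $H_n(X,\Z)$ form a nonzero finitely generated group $\Lambda\subset\C$. A birational morphism of smooth projective varieties has degree one, hence is surjective on integral homology. Resolving $g$, we see that $\omega$ and $g^*\omega$ have the same group of periods.

Thus every $\lambda$ lies in the ring $\{c\in\C:c\Lambda\subset\Lambda\}$. This ring embeds additively in $\Lambda$, so it is an order in a number field. Comparing total masses gives $|\lambda|=1$. Conjugating $X$, $\omega$ and $g$ by any $\sigma\in{\rm Aut}(\C)$ gives $|\sigma(\lambda)|=1$ as well. A number field has only finitely many integers all of whose conjugates have absolute value $1$.

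For general $m$, let $K=\C(X)$ and fix $0\ne\theta\in\Omega_1(X)$. Write $\omega=u^m\theta^m$ with $u\in\bar K$. On a smooth projective model $X'$ of $K(u)$, the form $\alpha=u\theta$ is integrable, with mass $[K(u):K]$ times that of $\omega$. Given $g$ with $g^*\omega=\lambda\omega$, extend $g^*$ to an automorphism $\tau$ of $\bar K$ and write $g^*\theta=J\theta$. Then $\tau(u)J=cu$ with $c^m=\lambda$. So $\tau$ preserves $K(u)$ and defines $g'\in\Bir(X')$ with $g'^*\alpha=c\alpha$. By the first case there are finitely many $c$, hence finitely many $\lambda$.

(2) The rational function $t=\eta/\omega$ would satisfy $t\circ g=t+1$, while $g$ preserves $|\omega|^{2/m}$. The sets $\{j\le{\rm Re}\,t<j+1\}$, $j\in\Z$, would then all have the same measure. They partition $X$ up to a null set, so the total mass would be $0$ or $\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{t-forms}]
We use induction on $\dim X$, the case of a point being trivial.

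\smallskip
{\it Step 1. There is a subgroup $G_0\subset G$ of finite index such that $\gamma\eta-\eta$ is integrable for all $\gamma\in G_0$ and $\eta\in V$.}

Call two linear maps $r:V\to\Omega_m(F)$ and $r':V\to\Omega_m(F')$ {\it equivalent} if $r=h^*\circ r'$ for some birational map $h:F\dashrightarrow F'$. The group $G$ acts on equivalence classes by precomposition.

Let $E$ be a component of $D$ with $r_E\ne0$ on $V$. For $\gamma=g^*|_V\in G$, the map $r_E\circ\gamma$ is equivalent to $r_{g(E)}$ by \eqref{c-res}. It is nonzero, so $g(E)$ is an lc place. By \eqref{l-toric}, its class is determined by the center of $g(E)$, which is one of finitely many strata. Hence the stabilizer $G_E$ of the class of $r_E$ has finite index in $G$.

For $\gamma\in G_E$ we have $r_E\circ\gamma=h^*\circ r_E$ for some $h\in\Bir(E)$. In particular $h^*$ preserves the subspace
$$r_E(V)\subset H^0\big(E,m(K_E+(D-E)|_E)\big).$$
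By induction there are finitely many possibilities for $h^*|_{r_E(V)}$, and so for $r_E\circ\gamma$. Therefore $\{\gamma\in G: r_E\circ\gamma=r_E\}$ has finite index in $G$. This also holds trivially if $r_E=0$ on $V$.

Let $G_0$ be the intersection of these subgroups over all components $E$ of $D$. For $\gamma\in G_0$, all residues of $\gamma\eta-\eta$ along $D$ vanish. So its poles have order less than $m$, and it is integrable.

\smallskip
{\it Step 2. The group $G_0$ is finite.}

For $0\ne\omega\in V$, let $M(\omega)$ be the group of those $\lambda$ for which $\gamma\omega=\lambda\omega$ for some $\gamma\in G_0$. If it contains some $\lambda\ne1$, then $\omega=(\gamma\omega-\omega)/(\lambda-1)$ is integrable. By \eqref{l-int}(1), $M(\omega)$ is therefore always finite.

In particular, the eigenvalues of any $\gamma\in G_0$ are roots of unity, so some power $\delta$ of $\gamma$ is unipotent. If $\delta\ne1$, there is an $\eta\in V$ such that $\omega=\delta\eta-\eta$ is nonzero and fixed by $\delta$. Since $\omega$ is integrable, this contradicts \eqref{l-int}(2). Hence every element of $G_0$ has finite order.

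By the Jordan--Schur theorem \cite[36.14]{CR62}, a torsion subgroup of $\GL_N(\C)$ has an abelian subgroup of finite index. Let $A\subset G_0$ be such a subgroup. Its elements commute and have finite order, so they have a common eigenbasis $\omega_1,\dots,\omega_N$. Then $A$ embeds in the finite group $M(\omega_1)\times\dots\times M(\omega_N)$. Thus $G_0$ and $G$ are finite.
\end{proof}

\section{Abundance for slc pairs}

We turn to \eqref{t-slc}. The statement is local on $S$, so we assume that $S$ is affine. From now on, pairs are projective over $S$ and {\bf B}-birational maps are taken over $S$. We need the following standard results.

\begin{theorem}\label{t-tools}\
\begin{enumerate}
\item {\rm(\cite[3.1]{KK10})} Every lc pair has a crepant projective birational modification which is $\Q$-factorial and dlt.
\item {\rm(\cite[4.16--4.19]{Kollar13})} A dlt pair $(P,\Delta_P)$ is snc with reduced boundary at the generic point of each lc center $Z$. Iterated residues in even degree give $(K_P+\Delta_P)|_Z=K_Z+\Delta_Z$ with $(Z,\Delta_Z)$ dlt. The lc centers of this pair are those of $P$ contained in $Z$, and this adjunction is transitive.
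\item {\rm(\cite[1.3.3]{BCHM10})} If a $\Q$-factorial klt pair is projective over $Y$ and its log canonical divisor is not pseudo-effective over $Y$, then some MMP over $Y$ ends with a Mori fiber space.
\item {\rm(\cite[5.48]{KM98})} If $(W,B)\to(P,\Delta_P)$ is a crepant log resolution of an lc pair, then $B^{=1}\to P$ has connected fibers.
\item {\rm(Koll\'ar's torsion freeness, cf. \cite[6.3]{Fujino11})} Let $\pi:W\to U$ be projective and surjective with $W$ smooth. If $H$ is Cartier and $H\sim_{\Q,U}K_W+\Theta$, where $\Theta$ has snc support and coefficients in $[0,1)$, then $R^1\pi_*\cO_W(H)$ is torsion free.
\item {\rm(\cite[5.8, 5.12]{Kollar13})} Let $\bar X$ be the normalization of an slc pair $(X,\Delta)$ and $D^n$ the normalized double locus. The gluing involution $\tau$ of $D^n$ preserves the different. For even $d$, a log $d$-canonical section on $\bar X$ descends to $X$ if and only if its residue on $D^n$ is $\tau$-invariant.
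\end{enumerate}
\end{theorem}

Fix a dlt modification of each component of $\bar X$. A {\it standard pair} is a product $(Z,\Delta_Z)\times(\P^1,0+\infty)^r$ of dimension at most $\dim X$, where $Z$ is one of these modifications or one of their lc centers. There are finitely many standard pairs. They are dlt, and their lc centers are again standard. By hypothesis we can fix an even $m$ such that $m$ times the log canonical divisor of each standard pair is Cartier and base point free.

Let $\cC$ be the class of pairs $(W,B)$, with $W$ smooth and ${\rm Supp}\,B$ snc, which are {\bf B}-birational to a standard pair. For such a pair put $T=B^{=1}$. All degrees $d$ below are positive multiples of $m$. There is a contraction $f:W\to Y$ with $\cO_W(d(K_W+B))=f^*L_d$, where $L_d=L_m^{d/m}$ is ample. {\bf B}-birational maps induce isomorphisms of $(Y,L_d)$.

We will use the following criterion.
\begin{itemize}
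\item[$(*)$] Let $\phi$ be a birational map between pairs proper over a common base. Suppose that, locally on the base, $\phi$ identifies nowhere vanishing log $m$-canonical sections of the two pairs. Then $\phi$ is {\bf B}-birational.
\end{itemize}
Indeed, on a common resolution both crepant boundaries equal $-\frac1m$ times the divisor of this form.

\begin{lemma}\label{l-closed}
If $(W,B)\in\cC$ and $E$ is a component of $T$, then $(E,(B-E)|_E)\in\cC$.
\end{lemma}

\begin{proof}
Passing to a higher model changes $E$ by a {\bf B}-birational morphism. So we may assume that $W$ maps to a standard pair $P$. Let $Z$ be the center of $E$ on $P$. Apply the formula of \eqref{l-toric} to local generators of $\cO_P(m(K_P+\Delta_P))$. By $(*)$, the map $\phi$ from $E$ to the standard pair $(Z,\Delta_Z)\times(\P^1,0+\infty)^{k-1}$ is {\bf B}-birational.
\end{proof}

\begin{definition}[cf. {\cite[Section 4]{Fujino00}}]
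An {\it admissible system} $s$ of level $k$ and degree $d$ assigns a section $s_W\in H^0(W,d(K_W+B))$ to each member of $\cC$ of dimension at most $k$, so that
\begin{enumerate}
\item $\phi^*s_{W'}=s_W$ for every {\bf B}-birational map $\phi:W\dashrightarrow W'$, and
\item $r_E(s_W)=s_E$ for every component $E$ of $T$.
\end{enumerate}
\end{definition}

\begin{prop}\label{p-desc}
Let $s$ be admissible of level $k-1$ and degree $d$. Let $(W,B)\in\cC$ have dimension $k$, and let $N=f(T)$ with its reduced structure. There is a unique $\bar s\in H^0(N,L_d|_N)$ which pulls back to $s_E$ on each component $E$ of $T$. Both $N$ and $\bar s$ are preserved by {\bf B}-birational maps.
\end{prop}

\begin{proof}
Uniqueness is clear. For a crepant birational morphism $W'\to W$ in $\cC$, the divisor $T'$ maps onto $T$, and the strict transform of each $E$ maps {\bf B}-birationally to $E$. So a solution for $W'$ is a solution for $W$. We may therefore pass to higher models, and the last assertion follows from existence and uniqueness.

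Since $d$ is even, $s_E$ and $s_{E'}$ both restrict to $s_F$ on each component $F$ of $E\cap E'$. So the $s_E$ glue to a section $s_T$ of $f^*L_d|_T$.

Let $(P,\Delta_P)$ be a $\Q$-factorial dlt pair which is {\bf B}-birational to $W$. If $N\ne Y$, put $U=Y$. If $N=Y$, then $K_P+\{\Delta_P\}\sim_{\Q,Y}-\lfloor\Delta_P\rfloor$ is not pseudo-effective over $Y$. In that case we use \eqref{t-tools}(3) to replace $P$ by a Mori fiber space $P\to U$ over $Y$. The new pair $(P,\Delta_P)$ is {\bf B}-birational to the old one by $(*)$. Moreover $(P,\{\Delta_P\})$ is klt and $\lfloor\Delta_P\rfloor$ is ample over $U$. In both cases we may assume that $W\to P$ is a morphism. Let $\pi:W\to U$ be the composite.

The divisor $A=T-\lfloor B\rfloor$ is effective and exceptional over $P$, and has no component in common with $T$. So $\pi_*\cO_W(A)=\cO_U$ and $\cO_T\subset\cO_T(A)$. In the exact sequence
$$\cO_U\to\pi_*\cO_T(A)\to R^1\pi_*\cO_W(A-T),$$
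the first map has image $\cO_{\pi(T)}$. The last sheaf is torsion free by \eqref{t-tools}(5), since $A-T\sim_{\Q,U}K_W+\{B\}$. Twisting by the pull back of $L_d$, we see that $s_T$ descends to $\pi(T)$ as soon as it does so over a dense open subset of $U$.

If $N\neq Y$, this condition is vacuous and we are done. If $N=Y$, then $\pi(T)=U$ and $U\to Y$ is a contraction. So it remains to show that $s_T$ is constant on the general fiber $T_u$ of $T\to U$.

By \eqref{t-tools}(4), $T$ maps onto $\lfloor\Delta_P\rfloor$ with connected fibers. If $\dim P-\dim U\ge2$, the ample divisor $\lfloor\Delta_P\rfloor_u$ is connected. Then so is $T_u$, and $s_T$ is constant on it.

Otherwise the general fiber of $\pi$ is $\P^1$, on which $B$ is effective of degree $2$. Only the case where $T_u$ consists of two points needs an argument. Exchanging them defines a birational involution $\iota$ of the horizontal part of $T$. On the geometric generic fiber, choose a coordinate $z$ placing the two points at $0$ and $\infty$. A local generator $\omega$ of $L_m$ then has the form $(dz/z)^m\otimes\theta$, with $\theta$ a form on the base. As $m$ is even, its two residues agree. By $(*)$, $\iota$ is {\bf B}-birational. So $\iota$ preserves $s_T$ as well as the residue of $\omega$, and $s_T/\omega^{d/m}$ takes the same value at the two points.
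\end{proof}

\begin{prop}\label{p-free}
For every $k$ there is a $d$ such that the admissible systems of level $k$ and degree $d$ have no common zero on any member of $\cC$ of dimension at most $k$.
\end{prop}

\begin{proof}
We use induction, starting from the vacuous case $k=-1$. Let $W_1,\dots,W_r$ represent the {\bf B}-birational classes of dimension $k$ in $\cC$. Take $d$ which works in level $k-1$. After replacing it by a multiple, each map $H^0(Y_i,L_d)\to H^0(N_i,L_d|_{N_i})$ is surjective and each $\mathcal I_{N_i}\otimes L_d$ is globally generated.

Let $G_i$ be the group of automorphisms of $H^0(Y_i,L_d)$ induced by {\bf B}-birational self-maps of $W_i$. We claim that it is finite. Let $S_i$ be the Stein factorization of $W_i\to S$. The maps which act trivially on $\C(S_i)$ form a subgroup of finite index. They act on the geometric generic fiber $(F,B_F)$ of $W_i\to S_i$, whose ground field is abstractly isomorphic to $\C$. Division by a nonzero element of $\Omega_d(S_i)$ embeds $H^0(Y_i,L_d)$ equivariantly in $H^0(F,d(K_F+B_F))$. So the claim follows from \eqref{t-forms}. Let $e$ be a common multiple of the $|G_i|$.

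Given $s$ of level $k-1$ and degree $d$, extend each $\bar s$ to a section $\sigma_i\in H^0(Y_i,L_d)$ and put
$$s'_{W_i}=\prod_{\gamma\in G_i}(\gamma\sigma_i)^{e/|G_i|}.$$
This section is invariant, so it defines a section on every member of the class of $W_i$. By \eqref{p-desc}, it restricts to $\bar s^{\,e}$ on $N_i$. Together with $s^e$, these sections form an admissible system of level $k$ and degree $de$.

As $s$ and the extensions vary, the $\sigma_i$ form a $G_i$-invariant vector space. It has no base point on $N_i$ by induction, and none outside $N_i$, as we see by taking $s=0$. Given $y\in Y_i$, we can thus choose $\sigma_i$ outside the finitely many hyperplanes $(\gamma\sigma_i)(y)=0$. Then $s'_{W_i}$ does not vanish at $y$.
\end{proof}

\begin{proof}[Proof of \eqref{t-slc}]
Apply \eqref{p-free} with $k=\dim X$, taking $d$ so divisible that $d(K_X+\Delta)$ is Cartier. Log resolutions of the components of $\bar X$ belong to $\cC$. So the admissible systems give log $d$-canonical sections on $\bar X$ with no common zero. Since $\tau$ preserves the different, it induces {\bf B}-birational maps between the strict transforms of the components of the double locus. The residues of our sections are therefore $\tau$-invariant. By \eqref{t-tools}(6) the sections descend to $X$, where they generate $\cO_X(d(K_X+\Delta))$.
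\end{proof}

\end{document}
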